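# Amenability and arithmetic in groups of piecewise affine homeomorphisms of an interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a finitely generated subgroup of Thompson's group $F$ or $T$ is amenable. In the opposite direction, every non-abelian group of piecewise affine homeomorphisms of an interval interprets the ring of integers by systems of equations. For subgroups of $F$, amenability is expressed by one universal sentence.

## 1. Introduction

Tuna Altınel and Alexey Muranov [1], extending work of Valery Bardakov and Vladimir Tolstykh [2], interpreted arithmetic in the groups of Thompson, Higman and Stein. We ask what can be decided about arbitrary *subgroups*, and give a positive and a negative answer.

The positive answer concerns amenability. Bleak, Brough and Hermiller [4] can decide whether finitely many elements of $F$ generate a solvable group, and Golan [14] whether they generate $F$. Amenability is harder to recognise. The group $F$ is non-amenable [22, 17] but has no non-abelian free subgroups. Its finitely generated elementary amenable subgroups have classes cofinal in $\varepsilon_0$ [3], so their construction from abelian groups cannot be checked step by step.

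**Theorem A.** *There is an algorithm which, given finitely many elements of $F$, or of $T$, decides whether they generate an amenable group.*

The negative answer concerns the group $\mathrm{PL}_+(I)$ of increasing piecewise affine homeomorphisms of $I=[0,1]$ with finitely many breakpoints.

**Theorem B.** *A subgroup $G$ of $\mathrm{PL}_+(I)$ interprets arithmetic with parameters if and only if it is non-abelian. In that case the ring $\mathbb Z$ is interpreted by systems of equations with coefficients in a finite subset of $G$. The solvability of such systems is undecidable, and $\mathrm{Th}(G)$ is hereditarily undecidable.*

**Theorem C.** *For a subgroup $G$ of $F$, the following are equivalent: $G$ is amenable; $G$ is elementary amenable; $G$ satisfies*
$$\forall x\,\forall y\ \big([xy^{-1},x^{-1}yx]=1\wedge[xy^{-1},x^{-2}yx^2]=1\ \to\ [x,y]=1\big).$$

Earlier results in the direction of Theorem B concern particular groups or groups with many local elements. Lasserre [19] showed that $F$ and $T$ are bi-interpretable with $\mathbb Z$, and Koberda and de la Nuez González [18] treat locally approximating groups. Equations are undecidable in $\mathbb Z\wr\mathbb Z$ by Dong [11] and in $F$ by Elliott and Levine [12]. Guba and Sapir [15] found $\mathbb Z\wr\mathbb Z$ in every non-abelian subgroup of $F$, but an arbitrary copy need not be definable. Section 3 avoids defining it. The use of congruences modulo $(t-1)^3$ there is Dong's idea.

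Theorem A needs two things. The first is that a subgroup of $F$ without copies of $F$ is elementary amenable, as Brin asked [7], [23, Problem 6.2]. We prove this in Sections 4–6. The second is a finite, checkable certificate for the absence of $F$, constructed in Section 7.

The cones of Section 4 are those of Muller and Schupp [21]; see [5, 16] for the tree-like geometry of Thompson group actions. Section 5 adapts Nash-Williams's minimal bad sequence argument and was suggested by Coquand's termination proof for debates [10]. The non-amenability of $F$ is used only to replace "elementary amenable" by "amenable" in Theorems A and C.

## 2. Generalities

### 2.1. Piecewise affine maps

Maps act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. The *support* of a map or group is the set of points it moves, and the components of the support are its *orbitals*. A finitely generated subgroup of $\mathrm{PL}_+(I)$ has finitely many orbitals. Its commutators are trivial near their endpoints.

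A map is *trivial at $x^+$* if it is the identity on some $[x,x+\varepsilon)$, and similarly at $x^-$. We write $G_x$ and $G_B$ for the stabilisers of a point and of an interval.

**Lemma 2.1** ([8]; [1, Lemmas 4.1, 4.2]). *If $f$ has orbital $J$, the piecewise affine homeomorphisms of $\overline J$ commuting with $f|_{\overline J}$ form an infinite cyclic group. It acts freely on $J$, and its elements are determined by their germs at $\inf J$.*

**Lemma 2.2** (Brin's ubiquity theorem [6]). *Suppose $G\le\mathrm{PL}_+(I)$ contains no copy of $F$, and $H\le G$ has orbital $(a,b)$. Then an element of $H$ is trivial at $a^+$ if and only if it is trivial at $b^-$.*

### 2.2. Groups under study

We use the following facts from [9]. The group $F$ has the presentation whose two relations appear in Theorem C, and its proper quotients are abelian. For a closed dyadic interval $D\subset(0,1)$, the subgroup $F_D$ of elements supported in $D$ is isomorphic to $F$. If $D\subset\operatorname{int}D'$, then $F_D\le[F_{D'},F_{D'}]$. The group $F$ is transitive on such intervals, and on pairs $D<D'$ of disjoint ones.

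In $F$, groups of one-sided germs at a fixed point are cyclic, and endpoints of orbitals of elements are rational.

Elementary amenable groups are closed under subgroups, quotients, extensions and directed unions. The group $F$ is not elementary amenable.

### 2.3. Decidability

We use Büchi's theorem [24]: the configurations of a pushdown system that are reachable from a given one form a regular set, which can be computed.

## 3. Interpretation of arithmetic

Let $G\le\mathrm{PL}_+(I)$ be non-abelian.

**Lemma 3.1.** *There are $a_0,b\in G$ with $b\neq1$ and $\overline{\operatorname{supp}b}\subset\operatorname{supp}a_0$.*

*Proof.* Let $H\le G$ be finitely generated and non-abelian. Choose $b_0\ne1$ in $[H,H]$ whose support meets as few orbitals of $H$ as possible, and let $J$ be one of them. Choose $a_0\in H$ moving the closed convex hull of $J\cap\operatorname{supp}b_0$ off itself. Then $[b_0,b_0^{a_0}]$ is trivial on $J$, hence trivial by minimality.

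Orbitals of commuting maps are equal or disjoint. So each orbital $O$ of $b_0$ satisfies $Oa_0=O$ or $Oa_0\cap O=\varnothing$. In the first case $b_0^{a_0}=b_0$ on $O$, by Lemma 2.1. In the second, $\overline O\subset\operatorname{supp}a_0$. Take $b=[b_0,a_0]$, which is nontrivial on $J$. ∎

Fix $a_0$. Choose $b$ as in the lemma so that its support meets as few orbitals $J_1,\dots,J_r$ of $a_0$ as possible. Let $C$ be the centraliser of $a_0$ in $G$.

If $c\in C$ is trivial on one $J_i$, then $[b,c]=1$ by minimality. Thus $c$ fixes a point of every $J_i$, and so is trivial on all of them. Hence $C$ acts on $J=\bigcup J_i$ as an infinite cyclic group, generated by some $c_0\in C$ moving the points of $J_1$ to the right.

Take $s>0$ so large that $a=c_0^s$ moves the convex hull of each $J_i\cap\operatorname{supp}b$ off itself. The conjugates $b^{a^n}$ generate an abelian group $M\cong\mathbb Z[t^{\pm1}]$, on which $a$ acts as $t$. It acts faithfully on $J_1$.

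**Lemma 3.2.** *Suppose $y\in G$ commutes with $b$, and $[y,a]$ agrees on $J_1$ with $m\in M$. Then $y$ agrees on $J_1$ with some $m'\in M$ such that $m=(t-1)m'$.*

*Proof.* Put $\beta=\inf(J_1\cap\operatorname{supp}b)$ and $D_n=[\beta a^n,\beta a^{n+1}]$. The map $y$ fixes $\beta$. On $J_1$ we have $a^y=am^{-1}$, which shifts the intervals $D_n$. So $J_1y^{-1}$ is an orbital of $a$ containing $\beta$, and $y$ preserves $J_1$.

From $y^a=ym$ on $J_1$ it follows inductively that $y$ fixes every $\beta a^n$. Being piecewise affine, $y$ is trivial on $D_n$ for large $|n|$. Transport $y|_{D_n}$ to $D_0$ by $a^{-n}$ and call it $y_n$. If $m=\sum e_nt^n$, then $y_{n-1}=y_nb^{e_n}$ on $D_0$. Hence every $y_n$ is a power of $b|_{D_0}$, which gives $m'$. ∎

*Proof of Theorem B.* Let $Z=\{c^s:[c,a_0]=1\}$. Each $z\in Z$ agrees on $J$ with a unique power $a^{\nu(z)}$, and $\nu\colon Z\to\mathbb Z$ is onto. We have
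$$\nu(z_1)+\nu(z_2)=\nu(z_3)\iff[b,z_1z_2z_3^{-1}]=1,$$
and taking $z_2=1$ defines equality.

Write $n_i=\nu(z_i)$. The element $w=[[b,z_1],z_2]\cdot[[b,z_3],a]^{-1}$ of $M$ corresponds to
$$(t^{n_1}-1)(t^{n_2}-1)-(t^{n_3}-1)(t-1).$$
This is divisible by $(t-1)^3$ exactly when $n_1n_2=n_3$. By three applications of Lemma 3.2, that divisibility is equivalent to the solvability in $G$ of
$$[y_0,b]=[y_1,b]=[y_2,b]=1,\qquad y_1=[y_0,a],\quad y_2=[y_1,a],\quad w=[y_2,a].$$

So $\nu$ interprets the ring $\mathbb Z$ by equations. The undecidability statements follow from Matiyasevich's theorem [20] and [1, Proposition 6.4]. Abelian groups are stable, so they do not interpret arithmetic. ∎

## 4. Graphs of germs

From now on $G\le F$ is generated by a finite symmetric set $S$. Choose $R\geq 1$ such that each $s\in S$ acts on binary expansions by replacing prefixes of length at most $R$ with prefixes of length at most $R$. For a word $u$ with $|u|\ge R$, let $us$ be the resulting word.

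Let $\mathbb W$ be the graph on the words of length at least $R$, with an edge labelled $s$ from $u$ to $us$ whenever $|us|\ge R$.

For $a\in[0,1)$, let $N(a)$ be the subgroup of $G$ trivial at $a^+$. Let $\Gamma(a)$ be the Schreier graph on $N(a)\backslash G$. A vertex $v=N(a)g$ is determined by the point $x(v)=ag$ together with its *height* $h(v)$, the base-two logarithm of the slope of $g$ at $a^+$. Here binary expansions do not end in ones.

For an integer $t\ge0$, the *cone* $\mathrm{Cone}(v,t)$ is the component of $v$ in the subgraph $\{h\le h(v)+t\}$.

**Lemma 4.1.** *Let $u$ consist of the first $R+t$ digits of $x(v)$. As a pointed labelled graph, $\mathrm{Cone}(v,t)$ is isomorphic to the component of $u$ in $\mathbb W$. The word $w$ corresponds to a vertex of height $h(v)+|u|-|w|$.*

*Proof.* Write $x(v)=0.uz$. Send $w$ to the vertex with point $0.wz$ and the stated height. The slope of $s$ on the interval with prefix $w$ is $2^{|w|-|ws|}$. So this injective assignment respects edges, and an edge leaves the cone exactly when $|ws|<R$. ∎

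Put $H=\lceil h/R\rceil$. It changes by at most $1$ along an edge. A *cell* is the set of vertices with $H=j$ in one component of $\{H\le j\}$.

**Lemma 4.2.** *There are integers $\delta,\kappa\ge1$, independent of $a$, such that:*

1. *cells have diameter at most $\delta$;*
2. *the cells, joined when they contain adjacent vertices, form a tree;*
3. *a connected set on which $H$ varies by at most $8\delta$ has at most $\kappa$ vertices.*

*Proof.* By Lemma 4.1, a cell corresponds to words of length less than $2R$ in one component of $\mathbb W$. This gives (1). A cell at level $j$ is adjacent to no other cell at level $j$, and to at most one at level $j+1$. This gives (2). For (3), apply Lemma 4.1 at a highest vertex of the set. ∎

## 5. Two lemmas on towers

In this section we are given points $a_0<a_1<\cdots$ of $[0,1)$ with $N(a_0)\ge N(a_1)\ge\cdots$. Put $\Gamma_l=\Gamma(a_l)$. There are label-preserving coverings $\pi\colon\Gamma_{l+1}\to\Gamma_l$, and $x(\pi v)<x(v)$. We write $v_j$ for the projection of $v$ to $\Gamma_j$.

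A *tower* is a sequence $A=(A_l)_{l\ge k}$ of nonempty finite sets $A_l\subset\Gamma_l$ with $\pi A_{l+1}\subset A_l$. It is *bounded* if the sizes $|A_l|$ are bounded. It is *$r$-connected* if any two points of each $A_l$ are joined by a chain in $A_l$ with steps of length at most $r$. *Connected* means $1$-connected. A *thread* is a compatible sequence of vertices $\omega_l\in A_l$.

**Proposition 5.1.** *Every connected tower is bounded.*

**Lemma 5.2.** *Let $A$ be a bounded $r$-connected tower. There is $j$ with the following property. If $A'\supset A$ is an $r$-connected tower with $A'_j=A_j$, then $A'_l=A_l$ and $\pi\colon A_{l+1}\to A_l$ is bijective for all $l\ge j$.*

*Proof.* The set $P$ of threads of $A$ is finite and nonempty. Choose $i$ such that, for $\omega,\omega'\in P$ and $g\in G$ of length at most $r$, the equality $\omega_ig=\omega'_i$ implies $\omega_lg=\omega'_l$ for every $l$. By König's lemma, choose $j\ge i$ such that $A_j$ projects into $P_i=\{\omega_i:\omega\in P\}$.

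Let $l\ge j$, and suppose $\omega_lg\in A'_l$ with $\omega\in P$ and $|g|\le r$. Then $\omega_ig=\omega'_i$ for some $\omega'\in P$, so $\omega_lg=\omega'_l$. By $r$-connectedness, $A'_l=P_l$. The case $g=1$ shows that distinct threads differ at level $l$. ∎

**Lemma 5.3.** *Let $(A_l)_{l\ge k}$ be an unbounded connected tower, and colour the vertices of $\Gamma_k$ with two colours. Then $A$ contains an unbounded $2\delta$-connected tower whose $k$-th term lies in the $\delta$-neighbourhood of one colour class.*

*Proof.* Suppose not. Colour each $\Gamma_l$ by projection to $\Gamma_k$. Let $Y_l$ consist of the $v\in A_l$ such that $v_k$ is within $\delta$ of both colours. Call the $2\delta$-connected components of $Y_l$ *clusters*.

*Step 1: the clusters are the edges of a tree.* Form a graph $\Xi_l$ on $A_l$ by joining vertices that are adjacent or lie in one cell. It consists of cliques arranged along a tree. Hence its cycle space modulo $2$ is generated by closed walks of length at most $4$.

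Such a walk has an even number of bichromatic edges, and their endpoints all lie in one cluster. So for each cluster $C$ there is a function $f_C\colon A_l\to\mathbb Z/2$ that changes exactly across the bichromatic edges of $\Xi_l$ with endpoints in $C$.

We claim that $f_C$ is constant on every other cluster $C'$. Take $v,w\in C'$ at distance at most $2\delta$. A geodesic between them meets every cell on the tree segment joining their cells. Every vertex of those cells is therefore within $2\delta$ of $v$ or $w$, and so is not in $C$. Since $A_l$ is connected, $\Xi_l$ contains a path from $v$ to $w$ inside those cells. Thus $f_C(v)=f_C(w)$.

Call $C$ *active* if $f_C$ is nonconstant, and call the fibres of the map $(f_C)_C$ *regions*. The colour is $\sum f_C$ up to a constant, so regions are monochromatic. By the claim, an active cluster meets exactly two regions.

Take the regions as vertices and the active clusters as edges. The resulting graph $\mathcal T_l$ is connected. Each edge $C$ separates it, as $f_C$ shows. So $\mathcal T_l$ is a tree.

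For a subtree $\mathcal S$, let $\langle\mathcal S\rangle$ be the union of its regions and of all active clusters meeting them. This set is $2\delta$-connected, because a path in $A_l$ that leaves the regions of $\mathcal S$ through a cluster can return only through that cluster.

Projection sends clusters into clusters. The functions $f_C\circ\pi$ and $\sum_{\pi C'\subset C}f_{C'}$ change across the same edges of $A_{l+1}$, so they differ by a constant. Hence $\pi$ sends regions into regions and induces a graph morphism $\mathcal T_{l+1}\to\mathcal T_l$. Moreover $\pi\langle\mathcal S\rangle\subset\langle\pi\mathcal S\rangle$.

*Step 2: a minimal sequence.* Consider sequences of nonempty subtrees $\mathcal S_l\subset\mathcal T_l$ with $\pi\mathcal S_{l+1}\subset\mathcal S_l$, for which the tower $\langle\mathcal S_l\rangle$ is unbounded. The sequence $(\mathcal T_l)$ is one.

The intersection of a chain of such sequences is again one. Indeed, if its tower were bounded, take $j$ from Lemma 5.2. Some member of the chain has the same $j$-th term, and its tower would be bounded too. By Zorn's lemma there is a minimal such sequence $(\mathcal S_l)$.

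Minimality gives $\pi\mathcal S_{l+1}=\mathcal S_l$. If every $\mathcal S_l$ were a single region, $\langle\mathcal S_l\rangle$ would be a tower as in the statement. So some $\mathcal S_l$ has an edge.

*Step 3: a stable edge.* For an edge $C$ of $\mathcal S_j$, put $t_C=R(2\delta|C|+2\delta+1)$. Call $C$ *stable* if the following holds for all $l\ge j$ and all edges $C'$ of $\mathcal S_l$ above $C$: the projection $C'\to C$ is bijective and preserves the first $R+t_C$ digits of $x$.

Suppose no edge is stable. Successive witnesses of instability, with the intermediate levels filled in, give a tower of clusters. Its $k$-th term lies in $Y_k$, so it is bounded by our assumption. By Lemma 5.2 its projections are eventually bijective. Along each of its finitely many threads $x$ increases, so any fixed number of digits is eventually constant. This contradicts the choice of the witnesses.

Fix a stable edge $C$ of $\mathcal S_j$ and a vertex $c\in C$. Put $m=H(c)+2\delta|C|$.

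*Step 4: one side of $C$ lies in a cone.* The cluster $C$ lies in one component of $\{H<m\}$. Each vertex of $A_j$ is joined to $C$ by a path on which $f_C$ is constant. Suppose both fibres of $f_C$ reached $H\ge m$. Following two such paths from $C$ until $H$ first equals $m$, we would get two vertices of one cell, outside $C$, with different values of $f_C$. This is impossible.

So $H<m$ on one fibre $B$ of $f_C$. The $2\delta$-neighbourhood of $B\cup C$ then lies in $\mathrm{Cone}(c,t_C)$.

*Step 5: pruning.* Deleting the edge $C$ splits $\mathcal S_j$ into two subtrees $\mathcal A$ and $\mathcal B$, with $\langle\mathcal B\rangle\subset B\cup C$.

Let $\mathcal U$ be a component of the preimage of $\mathcal B$ in $\mathcal S_l$. It is incident to an edge $C'$ above $C$. Let $c'\in C'$ lie above $c$. By stability and Lemma 4.1, $\mathrm{Cone}(c,t_C)$ lifts isomorphically through $c'$. The set $\langle\mathcal U\rangle$ is $2\delta$-connected, contains $c'$ and projects into $B\cup C$, so it lies in this lift. Thus projection is injective on $\langle\mathcal U\rangle$.

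It follows that $|\langle\mathcal U\rangle|\le|B\cup C|$. Also $C'$ is the only edge of $\mathcal S_l$ above $C$ incident to $\mathcal U$, since each such edge contains a lift of $c$.

The preimage $\mathcal A_l$ of $\mathcal A$ in $\mathcal S_l$ is therefore obtained by removing pendant subtrees, and is a subtree. By minimality, the sizes $|\langle\mathcal A_l\rangle|$ are bounded. The set $\langle\mathcal A_l\rangle$ contains all the disjoint clusters $C'$, so the number of components $\mathcal U$ is bounded too. Hence $|\langle\mathcal S_l\rangle|$ is bounded, a contradiction. ∎

*Proof of Proposition 5.1.* Let $A^0$ be an unbounded connected tower, and let $k$ be any of its levels. Colour $\Gamma_k$ by the parity of $\lfloor H/4\delta\rfloor$. On a $2\delta$-connected subset of the $\delta$-neighbourhood of a colour class, $H$ varies by less than $6\delta$. Apply Lemma 5.3 and take $\delta$-neighbourhoods. By Lemma 4.2(3), we get an unbounded connected tower, within $\delta$ of $A^0$, whose $k$-th term has at most $\kappa$ vertices.

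Repeat this $n$ times. We obtain unbounded connected towers $A^1,\dots,A^n$, each contained in the $\delta$-neighbourhood of the preceding one, and levels $k_1<\dots<k_{n+1}$ such that
$$|A^i_{k_i}|\le\kappa<|A^i_{k_{i+1}}|.$$

Any $v\in A^i_{k_{i+1}}$ lies in a connected subset with $\kappa+1$ vertices. Two of these have the same projection to level $k_i$. So some element of length at most $2\kappa$ fixes $v_{k_i}$ but not $v$.

Choose $l\ge k_{n+1}$ and two vertices of $A^n_l$ whose cells are at distance at least $2n\delta+2$ in the tree of cells. Each $A^i_l$ is connected and comes within $n\delta$ of both vertices. So all the $A^i_l$ meet one cell, midway between the two. Let $w$ be a vertex of that cell.

For each $i$, some $g_i$ of length at most $2\kappa+2\delta$ fixes $w_{k_i}$ but not $w_{k_{i+1}}$. The elements $g_1,\dots,g_n$ are distinct. This is absurd for large $n$. ∎

## 6. Subgroups without copies of $F$

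**Proposition 6.1.** *A subgroup of $F$ containing no copy of $F$ is elementary amenable.*

Let $K\le F$ be finitely generated. A *block* is an open interval $B$ whose $K$-translates are equal to it or disjoint from it. It is *full* if $K_B$ has no fixed point in $B$. Every orbital of $K_B$ in $B$ is a full block.

**Lemma 6.2.** *If $B$ is a full block, some element of $K_B$ is nontrivial at $(\inf B)^+$. There is no infinite sequence of full blocks with $\overline{B_{n+1}}\subset B_n$.*

*Proof.* In the Schreier graph on the translates of $B$, only finitely many edges carry a generator with a breakpoint in the corresponding translate. Removing them leaves finitely many components. Loops in these components act affinely, hence trivially, on their blocks. So $K_B|_B$ is finitely generated, and the first assertion follows.

Suppose a sequence $(B_n)$ exists, and put $y_n=\inf B_n$. The finite sets of breakpoints of generators and their inverses lying in $B_nK$ decrease. Discarding initial terms, we may assume them constant. Then every breakpoint in $B_0$ of an element of $K$ lies in $B_nK$ for every $n$. In particular, $y_n$ is not a breakpoint for $n\ge1$.

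We claim that if $g\in K_{B_0}$ is trivial at $y_0^+$, then it is trivial near $y_n$ for $n\ge1$. Otherwise, let $b<y_n$ be the last point such that $g$ is trivial at $b^-$. Then $b$ is a breakpoint, and $g$ has finitely many fixed points in $(b,y_n]$. For each $j\ge n$, the point $b$ lies in a translate of $B_j$, which $g$ must preserve. The right endpoints of these translates are infinitely many fixed points in $(b,y_n]$. This proves the claim.

Choose $s_n\in K_{B_n}$ nontrivial at $y_n^+$. Germ groups are cyclic, so $s_n^ps_0^q$ is trivial at $y_0^+$ for some $p\ne0$ and some $q$. By the claim it is trivial near $y_n$. Hence $s_0$ fixes $y_n$ and is nontrivial at $y_n^+$. This cannot hold for infinitely many $n$. ∎

*Proof of Proposition 6.1.* Suppose the proposition fails. We may take the counterexample $G$ finitely generated. Choose finitely generated subgroups $K_0=G$ and $K_{k+1}\le[K_k,K_k]$, none of them elementary amenable.

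The points $\inf\operatorname{supp}K_k$ increase to a limit $\xi$. The closure of $\operatorname{supp}K_{k+1}$ lies in $\operatorname{supp}K_k$, so every $K_k$ moves $\xi$. For each $y<\xi$, the group $K_j$ is trivial on $[0,y]$ for large $j$.

*Step 1: a block.* Fix $k$ and put $K=K_k$. We find a full $K$-block $B\ni\xi$ such that

$(*)$ the $K_B$-translates of every neighbourhood of $\xi$ cover $B$.

Start with the orbital of $K$ containing $\xi$. If the translates of an open neighbourhood in $B$ fail to cover $B$, the uncovered set is invariant and accumulates at both ends of $B$. So the component $W\ni\xi$ of the covered set is a block with $\overline W\subset B$. The group $K_W$ contains $K_j$ for large $j$, and so moves $\xi$. Replace $B$ by the orbital of $K_W$ containing $\xi$. By Lemma 6.2 the process stops.

Let $\Lambda$ be the closure of $\xi K_B$ in $B$. Let $Q$ be the normal subgroup of $K_B$ consisting of the elements trivial on $[0,\inf B+\varepsilon)$ for some $\varepsilon>0$. It contains $K_j$ for large $j$. It has no fixed point in $B$, since by $(*)$ its fixed set would contain $\xi$.

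*Step 2: a controlling point.* Choose $f\in K_B$ whose germ generates the germ group at $(\inf B)^+$. After multiplying by an element of $Q$, we may assume that $f$ has a fixed point in $B$. Let $p$ be the least one.

We claim that $pK_B=pQ$. Every point of $pK_B$ has the form $pg$ with $g\in K_B$ trivial at $(\inf B)^+$. By Lemma 2.2, some $[u,v]\subset B$ contains $p$ and $B\cap\operatorname{supp}g$. Choose $q\in Q$ with $uq>v$. Then $g(g^{-1})^q\in Q$ agrees with $g$ on $[u,v]$, which proves the claim.

The group $G_p$ has an orbital $(a,p)$, with $a\le\inf B$. By Lemma 2.2, $f\notin N(a)$, and every element trivial at $p^-$ lies in $N(a)$. Also $Q\le N(a)$. By $(*)$ and the claim, every open set meeting $\Lambda$ meets $pQ$. Conjugating by $Q$, we obtain:

$(**)$ an element of $G$ that is trivial on an open set meeting $\Lambda$ lies in $N(a)$.

*Step 3: nesting.* Give these objects the index $k$, and pass to a subsequence so that $K_{k+1}\le Q_k$. Then $\Lambda_{k+1}\subset\Lambda_k$ and $K_{k+1}\le N(a_k)$. Since $f_{k+1}\in Q_k$ is nontrivial at $a_{k+1}^+$, we have $a_{k+1}>a_k$.

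We show that $N(a_{k+1})\le N(a_k)$. Write $p=p_{k+1}$, and choose $y\in\Lambda_{k+1}$ between $\inf B_{k+1}$ and $p$. Its $f_{k+1}$-orbit accumulates at $p$ from the left. By $(**)$, every element trivial at $p^-$ therefore fixes $a_k$. So does $f_{k+1}$. These elements generate a subgroup of finite index in $G_p$. Finite orbits of increasing maps are points, so $G_p$ fixes $a_k$.

Let $g\in N(a_{k+1})$. Since $(a_{k+1},p)$ is an orbital of $G_p$ containing $y$, some $u\in G_p$ makes $g^u$ trivial near $y$. By $(**)$, $g^u\in N(a_k)$. As $u$ fixes $a_k$, we get $g\in N(a_k)$.

*Step 4: an unbounded tower.* Choose finite symmetric generating sets $S_k$ of $K_k$. Write $f_k$ and the elements of $S_{k+1}$ as words in $S_k$, and the elements of $S_0$ as words in $S$. Substitution gives a word in $S$ for each $f_k$. Let $A_l\subset\Gamma(a_l)$ be the image of the set of all prefixes of these words.

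Each $A_l$ is connected. It is finite, because for $k>l$ the word for $f_k$ is a concatenation of words for elements of $S_{l+1}\subset N(a_l)$. For $i<j\le l$ we have $f_j\in N(a_i)$ and $f_i\notin N(a_i)$. So $f_0,\dots,f_l$ have distinct images, and $|A_l|>l$. This contradicts Proposition 5.1. ∎

*Proof of Theorem C.* Proper quotients of $F$ are abelian, so the sentence says that $G$ contains no copy of $F$. Apply Proposition 6.1 and the non-amenability of $F$. ∎

## 7. Decidability of amenability

A copy of $F$ in $G$ can be found by search. We now show how to certify that there is none.

**Definition.** A point $p$ is *tied* to $a<p$ if $G_p$ fixes $a$, and an element of $G_p$ is trivial at $p^-$ exactly when it is trivial at $a^+$. A *certificate* is a finite set $P\subset(0,1)$ of rationals that contains the breakpoints of the elements of $S$ and has the following property: for each $p\in P$, either $G_p$ is trivial at $p^-$, or $p$ is tied to a point of $PG\cup\{0\}$.

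The last property passes to all points of $PG$. This set contains every breakpoint of every element of $G$.

**Proposition 7.1.** *$G$ has a certificate if and only if it contains no copy of $F$.*

*Proof.* Suppose $G$ contains no copy of $F$. If $g\in G_p$ is nontrivial at $p^-$, Lemma 2.2 ties $p$ to the point $a$ for which $(a,p)$ is an orbital of $G_p$. This $a$ is an endpoint of an orbital of $g$.

For each breakpoint $c$ of a generator, choose $g_c\in G_c$ nontrivial at $c^-$, if there is one. Let $P$ consist of these breakpoints and the endpoints in $(0,1)$ of the orbitals of the $g_c$. The required property holds at the breakpoints of the generators, hence on their orbits. At any other point of $P$, the corresponding $g_c$ has no breakpoint and so is nontrivial on both sides. The property holds there too.

Conversely, suppose $G$ has a certificate and contains a copy $L$ of $F$. Let $L_D\le L$ correspond to $F_D$. Let $J_1(D)<\dots<J_r(D)$ be the orbitals on which $L_D$ is non-abelian, and hence faithful. The number $r\ge1$ does not depend on $D$.

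Let $D\subset\operatorname{int}D'$. Each $J_i(D)$ lies in some $J_j(D')$. By faithfulness, each $J_j(D')$ contains some $J_i(D)$. Together with $L_D\le[L_{D'},L_{D'}]$, this gives
$$J_i(D)\subset J_i(D'),\qquad\overline{\operatorname{supp}L_D}\subset\textstyle\bigcup_iJ_i(D').\tag{1}$$

Write $J=J_1$. If $D$ and $D'$ are disjoint, then so are $J(D)$ and $J(D')$. Otherwise the commuting groups $L_D$ and $L_{D'}$ would share this orbital. A nontrivial element of one would have no fixed point there, and Lemma 2.1 would make the other abelian on it. By transitivity on pairs, and after reflecting the standard interval if necessary, $D<D'$ implies $J(D)<J(D')$.

Choose $D_0\subset E$, and $f\in L_E$ whose counterpart in $F$ moves $D_0$ off itself. Then $f$ moves $J(D_0)$ off itself. Let $[u,c]$ be the component of $\overline{\operatorname{supp}f}$ containing $J(D_0)$.

The point $c$ is a breakpoint of $f$, so it is tied to some $c_1<c$, and $f$ is nontrivial at $c_1^+$. If $f$ is also nontrivial at $c_1^-$, then $c_1$ is tied to some $c_2$, and so on. These points are endpoints of orbitals of $f$, so the process stops at a point $e$ with $f$ trivial at $e^-$. Thus $e\le u$, and $G_c$ fixes $e$. By (1), both $e$ and $c$ lie in $J(E')$ whenever $E\subset\operatorname{int}E'$. Fix such an $E'$.

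Choose $D_1<E'$, and $D_2<D_3$ inside $\operatorname{int}D_0$. Choose $D'$ and $D''$ with
$$D_1\cup D_2\subset\operatorname{int}D',\qquad D'\subset\operatorname{int}D'',\qquad D''<D_3.$$
The point $e$ lies between $J(D_1)$ and $J(D_2)$, so $e\in J(D')$. Hence $L_{D'}$ moves $e$.

On the other hand, $c\notin J(D'')$, since $J(D'')<J(D_3)<c$. Also $c\notin J_i(D'')$ for $i>1$, by (1) applied to an interval containing $E'\cup D''$ in its interior. So $L_{D'}$ fixes $c$. This contradicts the fact that $G_c$ fixes $e$. ∎

The stabiliser $G_p$ need not be finitely generated, so it is not obvious that a tie can be checked.

**Lemma 7.2.** *Given $S$ and a rational $p\in(0,1)$, one can compute words $g_1,\dots,g_m$, words $r_1,\dots,r_n$ and regular languages $W_1,\dots,W_n$ over $S$ with the following properties. The group $G_p$ is generated by the $g_j$ and the elements $wr_iw^{-1}$ with $w\in W_i$. All the elements $wr_iw^{-1}$ are trivial at $p^-$.*

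*Proof.* Here we use binary expansions not ending in zeros. Write each point of $pG$ as $0.uz$, with $z$ purely periodic and $u$ as short as possible. Only finitely many $z$ occur. Enlarge $R$ so that $|u|\le R$ for $p$ itself.

Consider the Schreier graph of $pG$. Finitely many of its vertices have $|u|\le R$. Splitting off the last letter of $u$ identifies the rest with finitely many copies of components of $\mathbb W$. Each of these components contains a word of length less than $2R$. A loop inside a copy acts trivially on a left neighbourhood of its base point.

Call a component of $\mathbb W$ a *type* if it contains a word of length less than $2R$, and choose such a word as its base. There are finitely many types. Splitting off the last letter decomposes each type into its words of length $R$ and finitely many copies of types. By Büchi's theorem, connectivity in $\mathbb W$ is decidable. So all these decompositions can be computed. We can also compute $\ell>2R$ such that connected words of length at most $2R$ are joined through words of length less than $\ell$.

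For each type $\Delta$, let $\Delta_\ell$ be the component of its base among the words of length at most $\ell$. Compute generating loops of this finite graph. For each copy of a type in $\Delta$, fix a path in $\Delta_\ell$ to the base of that copy.

Take any based loop in $\Delta$. Its excursions into the copies start and end at words of length at most $2R$. Join these words to the bases of their copies by the short paths above. This expresses the loop as a product of loops in $\Delta_\ell$ and of based loops in the copies, conjugated by the fixed paths. If the longest word on the original loop has length $\lambda>\ell$, then the new loops, read in their own types, involve only words of length less than $\lambda$.

By induction on $\lambda$, the loops of $\Delta$ are generated by the computed loops of the types, conjugated by concatenations of fixed paths. These concatenations are read by a finite automaton whose states are the types. The same decomposition, applied once to the Schreier graph of $pG$, supplies the $g_j$ and the initial transitions of the automaton. ∎

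**Corollary 7.3.** *For rationals $0\le a<p<1$, it is decidable whether $G_p$ is trivial at $p^-$, and whether $p$ is tied to $a$.*

*Proof.* The first question is answered by inspecting the $g_j$. For a tie, three conditions are necessary and sufficient:

1. every $g_j$ fixes $a$;
2. the vectors of logarithmic slopes of the $g_j$ at $p^-$ and at $a^+$ are both zero or are nonzero multiples of each other;
3. $r_i$ is trivial at $(aw)^+$ for every $i$ and every $w\in W_i$.

The first two are finite computations. Whether $r_i$ is trivial at $x^+$ depends on a computable number of initial digits of $x$. The expansions of the points $aw$ are produced by a pushdown system: its control holds the state of an automaton for $W_i$ and the position in the periodic tail of $a$, and its stack holds the prefix. By Büchi's theorem we can compute which initial digits occur. ∎

*Proof of Theorem A.* For $G\le F$, run two searches in parallel. One looks for a pair of elements violating the sentence of Theorem C. The other enumerates finite sets $P$ together with proposed ties to points of $PG\cup\{0\}$, and checks them by Corollary 7.3. By Proposition 7.1 exactly one search succeeds. By Theorem C, $G$ is amenable exactly when the second does.

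Now let $G\le T$ be finitely generated. It acts by prefix replacements on $\{0,1\}^{\mathbb N}$. For each $n$, invariance of a probability measure imposes finitely many rational linear conditions on the masses of the cylinders of length at most $n$. Search for an $n$ at which these conditions are infeasible. If one is found, $G$ is not amenable. In parallel, search for a finite orbit of rational points on the circle.

One of the searches succeeds. If all the conditions are feasible, compactness gives an invariant probability measure, and hence one on the circle. The rotation number is then a homomorphism whose kernel fixes the support of this measure. Rotation numbers in $T$ are rational [13], so the kernel has finite index and is finitely generated. Its fixed set is nonempty and contains a rational point, whose $G$-orbit is finite.

Given such a point $p$, compute generators of the finite-index subgroup $G_p$. Lift it to a group acting on $[p,p+1]$. If $p$ is dyadic, this is a subgroup of a copy of $F$.

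Otherwise, the germs at $p$ are powers of one dyadic affine map $\gamma$ fixing $p$. Choose a dyadic piecewise affine homeomorphism $\varphi$ of $\mathbb R$ with germ $\gamma$ at $p$, supported in $(p-\frac12,p+\frac12)$. Extend an element with germ $\gamma^n$ by $\varphi^n$ to the left of $p$, and by the translate of $\varphi^n$ to the right of $p+1$. This embeds $G_p$ effectively in a copy of $F$. Apply the first algorithm. ∎

## 8. Open questions

The proof of Proposition 5.1 relies on prefix replacements, through Lemma 4.1. We have not been able to remove this reliance, so the Brin–Sapir conjecture in the general form stated in [3] is not settled here.

**Question 1.** Is every subgroup of $\mathrm{PL}_+(I)$ without copies of $F$ elementary amenable? Is amenability decidable for finitely generated subgroups of Stein's groups?

Our algorithm recognises elementary amenability without computing the class.

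**Question 2.** Is the class of a finitely generated elementary amenable subgroup of $F$ computable? Is it always below $\varepsilon_0$, as the conjectures of [3] predict?
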